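# Birkhoff's problem and weighted projective lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we classify the embeddings of a subgroup into a finite abelian group annihilated by $p^6$. This is the only case of Birkhoff's problem which is neither of finite nor of wild type. The indecomposable embeddings are parametrized by vector bundles on the weighted projective line of type $(2,3,6)$ over $\mathbb F_p$. The method also reaches into the wild range: for $n\le 12$, the subgroups of $p^n$-bounded abelian groups have the same classification as the invariant subspaces of nilpotent operators of degree at most $n$ over $\mathbb F_p$. We obtain similar results for chains of subgroups and for parabolic double cosets in $GL_N(\mathbb Z/p^n)$.

## 1. Introduction

The subject of this paper is the link between weighted projective lines and a classical question on finite abelian groups. Birkhoff [B] asked in 1935 for the classification of the pairs $A\subseteq B$, where $B$ is a finite abelian group with $p^nB=0$. The analogous question for nilpotent operators is governed by the weighted projective line of type $(2,3,n)$, by a theorem of Kussin, Lenzing and Meltzer [KLM]. Their theorem needs a ground field and a grading, and abelian groups have neither. We remove this obstacle by carrying out Lenzing's $p$-cycle construction [Le, R] over a discrete valuation ring.

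More precisely, let $\Lambda$ be a commutative local uniserial ring of length $n\ge2$ with residue field $k$. The main examples are $\mathbb Z/p^n$ and $k[T]/(T^n)$. Denote by $\mathcal S_m(\Lambda)$ the category of chains $A_1\subseteq\cdots\subseteq A_m$ of finitely generated $\Lambda$-modules. Birkhoff's problem concerns $\mathcal S_2(\mathbb Z/p^n)$. This category has finitely many indecomposables for $n\le5$, by Richman–Walker [RW], and it is wild for $n\ge7$, by Ringel–Schmidmeier [RS1]. For $n=6$, Ringel and Schmidmeier [RS2] classified the objects of $\mathcal S_2(k[T]/(T^6))$ by covering theory. To our knowledge, the case of $\mathbb Z/p^6$ has remained open. Our first result settles it.

**Theorem 1.1.** (See Theorem 4.5) *Let $\Lambda$ have length $n\le6$. The indecomposable objects of $\mathcal S_2(\Lambda)$ are in bijection with the indecomposable vector bundles of slope in $[0,1)$ on the weighted projective line $\mathbb X(2,3,n)$ over $k$, with four line bundles omitted.*

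Here slopes are normalized so that the line bundle $\mathcal O(\vec x_3)$ attached to the weight $n$ has slope $1$. For $n=6$ the weighted projective line is tubular, and its vector bundles are known [LM].

The parameter set in Theorem 1.1 does not see the difference between $\mathbb Z/p^n$ and $\mathbb F_p[T]/(T^n)$. This independence of the ring continues well beyond the tame case. The *type* of a $\Lambda$-module is the partition formed by the lengths of its cyclic summands.

**Theorem 1.2.** (See Theorem 4.4) *Assume that $(m-1)(n-4)\le8$, and that $k$ is perfect if equality holds. Then there is a bijection between the isomorphism classes of objects in $\mathcal S_m(\Lambda)$ and in $\mathcal S_m(k[T]/(T^n))$. It preserves direct sums, the types of all the modules $A_j$ and $A_j/A_i$, and the lengths of all Hom spaces. For finite $k$ it also preserves the orders of automorphism groups.*

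For $m=2$ the condition reads $n\le12$, so it includes the six wild cases $7\le n\le12$. It also includes all $m$ when $n\le4$, and the three tame cases $(m,n)=(2,6),(3,4),(5,3)$ found by Simson [S] for $k[T]/(T^n)$. The closest earlier result is due to Gao, Külshammer, Kvamme and Psaroudakis [GKKP], who compare the monomorphism categories of two uniserial rings of length $3$.

Both theorems come from a statement about arbitrary weight triples. Let $\operatorname{Fl}_{a,b}(\Lambda)$ be the category of finitely generated free $\Lambda$-modules equipped with two flags of direct summands, of lengths $a$ and $b$. Its isomorphism classes are the double cosets of $GL_N(\Lambda)$ by two parabolic subgroups with $a$ and $b$ blocks. For Borel subgroups these were studied by Onn, Prasad and Vaserstein [OPV].

**Theorem 1.3.** (See Theorems 3.4 and 4.2) *Assume that $\frac1a+\frac1b+\frac2n\ge1$, and that $k$ is perfect if equality holds. Then the isomorphism classes of objects in $\operatorname{Fl}_{a,b}(\Lambda)$ are in bijection with the isomorphism classes of pairs $(F,\xi)$, where*

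- *$F$ is a vector bundle on $\mathbb X(a,b,n)$ over $k$ with all Harder–Narasimhan slopes in $[0,1)$;*
- *$\xi\in\operatorname{Ext}^1(F,F(\vec x_3))$.*

*The lengths of the Hom spaces depend only on these pairs, and not on $\Lambda$.*

Some numerical hypothesis is necessary for such a comparison: we give a counterexample for $n=4$ and large $a,b$ in Proposition 4.7. We do not know whether our bound is optimal. In particular, we do not know whether Theorem 1.2 holds for $m=2$ and $n\ge13$.

The proof regards a pair of flags as a module over the arithmetic triangle singularity $x^a+y^b+\pi^n$, and $\mathbb X(a,b,n)$ as the exceptional curve of a weighted blow-up. The idea of classifying modules by restriction to an exceptional curve is due to Kahn [K]. The normalization by elementary modifications goes back to Langton [La], and in the form used here to Chen–Sun [CS]. The main new step is Proposition 3.3: vector bundles on the curve can be lifted to its first infinitesimal neighbourhood so that all morphisms lift, although this neighbourhood need not be defined over a field.

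The paper is organized as follows. Section 2 collects facts on weighted projective lines and expresses pairs of flags as cycles. In Section 3 we construct the blow-up and the normal form $(F,\xi)$. In Section 4 we compute the numerical invariants from the normal form, with the help of the reduction and insertion functors of [R], and deduce the theorems above.

## 2. Preliminary

Throughout, $a,b,n\ge2$ are integers. Every commutative local uniserial ring of finite length is a quotient of a complete discrete valuation ring [H]. So we write $\Lambda=\mathfrak o/(\pi^n)$, where $\mathfrak o$ is a complete discrete valuation ring with uniformizer $\pi$ and residue field $k$. The length of an $\mathfrak o$-module is denoted by $\ell(-)$, and $D=\operatorname{Hom}_k(-,k)$.

An additive functor is an *epivalence* if it is full, dense and reflects isomorphisms. An epivalence induces a bijection on isomorphism classes which is compatible with direct sums. It also induces isomorphisms between the endomorphism rings modulo their radicals.

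### 2.1. The weighted projective line

Let $\mathbb L$ be the abelian group generated by $\vec x_1,\vec x_2,\vec x_3$ with relations $a\vec x_1=b\vec x_2=n\vec x_3=:\vec c$. The weighted projective line $\mathbb X=\mathbb X(a,b,n)$ is defined by the $\mathbb L$-graded algebra
$$S=k[x,y,z]/(x^a+y^b+z^n),$$
where $x,y,z$ have degrees $\vec x_1,\vec x_2,\vec x_3$. Put $\vec\omega=\vec c-\vec x_1-\vec x_2-\vec x_3$. We use the following facts from [GL], which hold over any field.

1. The category $\operatorname{coh}\mathbb X$ is hereditary, and $D\operatorname{Ext}^1(F,G)\cong\operatorname{Hom}(G,F(\vec\omega))$.
2. The line bundles are the $\mathcal O(\vec l)$ with $\vec l\in\mathbb L$. For any $\vec l_0$, those with $\vec l_0\le\vec l\le\vec l_0+\vec c$ form a basis of $K_0(\mathbb X)$.
3. Every vector bundle has a Harder–Narasimhan filtration. We call the slopes of its factors the *slopes* of the bundle. If all slopes of $F$ exceed all slopes of $G$, then $\operatorname{Hom}(F,G)=0$.
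4. The semistable bundles of a fixed slope form an abelian length category, whose simple objects are the stable bundles.

We scale the degree so that $\mathcal O(\vec x_3)$ has slope $1$, and write $F(j)=F(j\vec x_3)$ for $j\in\mathbb Z$. The slope of $\mathcal O(\vec\omega)$ is then
$$\kappa=n\Big(1-\frac1a-\frac1b\Big)-1 .$$
Thus $\kappa\le0$ if and only if $\frac1a+\frac1b+\frac1n\ge1$, and $\kappa\le1$ if and only if $\frac1a+\frac1b+\frac2n\ge1$. Our main hypothesis is
$$\kappa<1,\quad\text{or}\quad \kappa=1\text{ and $k$ is perfect}.\tag{$*$}$$

A vector bundle is called *normalized* if all its slopes lie in $[0,1)$.

**Lemma 2.1.** *Let $F$ and $G$ be normalized. Then $\operatorname{Hom}(F,G(j))=0$ for $j<0$, and $\operatorname{Ext}^1(F,G(j))=0$ for $j\ge\kappa+1$.*

*Proof.* For $j<0$ the slopes of $G(j)$ are negative. The second space is dual to $\operatorname{Hom}(G(j),F(\vec\omega))$. Here the source has slopes $\ge j$ and the target has slopes $<\kappa+1$. ∎

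### 2.2. Pairs of flags and cycles

An object of $\operatorname{Fl}(\Lambda)=\operatorname{Fl}_{a,b}(\Lambda)$ is a finitely generated free $\Lambda$-module $V$ with two chains of direct summands
$$0=U_0\subseteq U_1\subseteq\cdots\subseteq U_a=V,\qquad 0=W_0\subseteq W_1\subseteq\cdots\subseteq W_b=V.$$
Morphisms are linear maps preserving both chains. The *dimension vector* of $V$ records the ranks of the $U_i$ and $W_j$.

Let $Q=\mathfrak o[[u]]$ and $v=-u-\pi^n$. Then $Q/(u)\cong\mathfrak o\cong Q/(v)$ and $Q/(u,v)=\Lambda$. The ring
$$R=Q[x,y]/(x^a-u,\ y^b-v)$$
is graded by $\mathbb L/\mathbb Z\vec x_3=\mathbb Z/a\times\mathbb Z/b$, and it satisf$\text{ies}$ $x^a+y^b+\pi^n=0$. Let $\mathcal C$ be the category of finitely generated graded $R$-modules $M=\bigoplus M_{i,j}$ which are free over $Q$. In the language of [Le, R], $\mathcal C$ arises from the free $Q$-modules by forming $a$-cycles along $u$ and $b$-cycles along $v$.

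**Lemma 2.2.** *The category $\mathcal C$ is equivalent to the category of triples $(L,\tilde U,\tilde W)$, where $L$ is a finitely generated free $Q$-module, and $\tilde U$, $\tilde W$ are flags of $\mathfrak o$-direct summands, of lengths $a$ and $b$, in $L/uL$ and $L/vL$ respectively. Reduction modulo $(u,v)$ is an epivalence $\rho:\mathcal C\to\operatorname{Fl}(\Lambda)$.*

*Proof.* Given $M$, put $L=M_{0,0}$ and $L_{ij}=x^{a-i}y^{b-j}M_{i,j}\subseteq L$ for $0\le i\le a$ and $0\le j\le b$. Since $x$ and $y$ act injectively, this family of submodules determines $M$. The module $L/L_{ib}$ is killed by $u$ and has projective dimension at most $1$ over $Q$, so it is free over $\mathfrak o$. Hence the $\tilde U_i=L_{ib}/uL$ form a flag of direct summands, and so do the $\tilde W_j=L_{aj}/vL$. Moreover $L_{ij}=L_{ib}\cap L_{aj}$, because both sides are reflexive and they agree after inverting $u$ or $v$.

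Conversely, given a triple, let $L_{ib}$ and $L_{aj}$ be the preimages of $\tilde U_i$ and $\tilde W_j$ in $L$. They are free, so their intersections are reflexive, hence free. These intersections define an object of $\mathcal C$. This proves the first statement.

The functor $\rho$ is dense since flags lift from $\Lambda$ to $\mathfrak o$. It reflects isomorphisms by Nakayama's lemma. Let $f:\rho M\to\rho M'$ be a morphism. Using bases adapted to the flags, lift $f$ to a map $L/uL\to L'/uL'$ preserving the first flag, and to a map $L/vL\to L'/vL'$ preserving the second. Since $Q/(uv)=Q/(u)\times_\Lambda Q/(v)$, the two lifts glue to a map modulo $uv$. This map lifts to $L$, so $\rho$ is full. ∎

The *rank* of $M$ is the rank of $L$. The objects of rank one are the $ab$ degree shifts of $R$.

Let $M^1$, $M^2$, $M^0$ be the objects obtained from $M$ by replacing the second flag, the first flag, and both flags, respectively, by the trivial flag $0=\cdots=0\subseteq L/vL$ or $0=\cdots=0\subseteq L/uL$. In terms of cycles, we apply the reduction functors of [R] until one term is left, and then the insertion functors. The identity of $L$ gives a complex
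$$0\to M^0\to M^1\oplus M^2\to M\to0.\tag{2.1}$$
After inverting $y$ we have $M^1=M$ and $M^0=M^2$, and symmetrically after inverting $x$. So (2.1) is exact after inverting $x$ or $y$. Choosing a basis of $L$ adapted to the remaining flag shows that $M^0$, $M^1$ and $M^2$ are direct sums of objects of rank one. They are determined by the dimension vector of $\rho M$.

## 3. Normal forms for cycles over a discrete valuation ring

In this section we attach a pair $(F,\xi)$ on $\mathbb X$ to every object of $\mathcal C$, and show that under $(*)$ it is a complete invariant.

### 3.1. The weighted blow-up

Consider the $\mathbb L$-graded ring
$$\mathcal R=Q[x,y,z,t]/(x^a+y^b+z^n,\ \ zt-\pi,\ \ x^at^n-u),\qquad \deg t=-\vec x_3 .$$
It is the flat base change of $\mathfrak o[x,y,z,t]/(x^a+y^b+z^n,\,zt-\pi)$ along $\mathfrak o[u]\to Q$, where $u$ acts as $x^at^n$. Hence $t$ is a nonzerodivisor, and
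$$\mathcal R/(t)=S,\qquad \mathcal R/(t-1)=R,\qquad y^bt^n=v.$$
Let $\mathcal X$ be the quotient stack of $\operatorname{Spec}\mathcal R\setminus V(x,y,z)$ by the diagonalizable group with character group $\mathbb L$. We record its basic properties.

*Charts.* The open sets $x\neq0$ and $y\ne0$ cover $\mathcal X$. A coherent sheaf consists of finitely generated graded modules over $\mathcal R[x^{-1}]$ and $\mathcal R[y^{-1}]$, glued over $\mathcal R[(xy)^{-1}]$. Its cohomology is the degree zero part of the Čech complex. In particular $H^2=0$.

*Properness.* Inspecting monomials shows that $\bigoplus_{d\ge0}\mathcal R_{d\vec c}$ is generated over $Q$ by $x^a$ and $y^b$, and is the Rees algebra of the ideal $(u,v)$. So $\mathcal X$ is a tame stack, proper over $Q$, whose coarse space is the blow-up of this ideal. It follows that $H^1(\mathcal F)$ has finite length for every coherent sheaf $\mathcal F$. Since $n\vec x_3=\vec c$, Serre's vanishing theorem gives $H^1(\mathcal F(j))=0$ for $j\gg0$.

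*The exceptional curve.* The Cartier divisor $t=0$ is $\mathbb X$, and it has the same support as the closed fibre of $\mathcal X$ over $Q$. By properness, every nonempty closed subset of $\mathcal X$ meets $\mathbb X$. We write $F,G$ for the restrictions to $\mathbb X$ of vector bundles $\mathcal F,\mathcal G$ on $\mathcal X$. Multiplication by $t$ gives exact sequences
$$0\to\mathcal F(j+1)\to\mathcal F(j)\to F(j)\to0.\tag{3.1}$$

*The complement.* The open part $\mathcal X^\circ=\mathcal X\setminus\mathbb X$ is the punctured graded spectrum of $R$. The objects of $\mathcal C$ are locally free on $\mathcal X^\circ$, by the remarks on (2.1). Conversely, a vector bundle on the punctured spectrum of $Q$ has a finitely generated free module of sections. Hence $\mathcal C$ is equivalent to the category of vector bundles on $\mathcal X^\circ$.

A *lattice* for $M\in\mathcal C$ is a vector bundle $\mathcal F$ on $\mathcal X$ whose restriction to $\mathcal X^\circ$ is identified with $M$. It is *normalized* if $F$ is normalized.

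**Proposition 3.1.** *Every $M\in\mathcal C$ has a normalized lattice. If $\mathcal F$ and $\mathcal G$ are normalized lattices for $M$ and $N$, then*
$$\operatorname{Hom}(\mathcal F,\mathcal G(-r))=\operatorname{Hom}_{\mathcal C}(M,N)\quad\text{for all } r\ge0.$$
*In particular, the normalized lattice is unique and functorial.*

*Proof.* The module $\operatorname{Hom}_{\mathcal C}(M,N)$ is the increasing union of the $\operatorname{Hom}(\mathcal F,\mathcal G(-r))$. By (3.1), the quotient of the $r$-th term by the previous one embeds in $\operatorname{Hom}(F,G(-r))$. This vanishes for $r\ge1$, which proves the formula.

For existence, let $\mathcal F$ be the double dual of a coherent extension of $M$ to $\mathcal X$. Then $t$ acts injectively on $\mathcal F$, and $F$ is torsion-free on the curve $\mathbb X$, hence locally free. So $\mathcal F$ is a lattice. After replacing $\mathcal F$ by $\mathcal F(-r)$ with $r\gg0$, all slopes of $F$ are $<1$.

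Suppose that $F$ has a negative slope. Let $0\to K\to F\to C\to0$ be the step of its Harder–Narasimhan filtration in which $C$ carries the negative slopes. Then $\mathcal F'=\ker(\mathcal F\to C)$ is again a lattice. The inclusions $\mathcal F'(1)\subseteq\mathcal F(1)\subseteq\mathcal F'$ give an exact sequence
$$0\to C(1)\to F'\to K\to0 .$$
Hence all slopes of $F'$ are $<1$, and they are at least $\min\{0,\mu+1\}$, where $\mu$ is the least slope of $F$. After finitely many such steps we reach a normalized lattice. ∎

### 3.2. Functorial lifts

Let $\mathcal X_2\subset\mathcal X$ be defined by $t^2=0$. A *lift* of a vector bundle $F$ on $\mathbb X$ is a vector bundle $\tilde F$ on $\mathcal X_2$ whose restriction to $\mathbb X$ is identified with $F$. We recall the usual deformation theory.

Bundles lift uniquely on each of the two charts, and the gluing map lifts as well. So lifts exist, and their isomorphism classes form a torsor under $\operatorname{Ext}^1(F,F(1))$. We write the action as $\tilde F+\xi$. For lifts $\tilde F,\tilde G$, the sequence
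$$0\to\mathcal Hom(F,G)(1)\to\mathcal Hom(\tilde F,\tilde G)\to\mathcal Hom(F,G)\to0$$
has a $k$-linear connecting map
$$\operatorname{ob}:\operatorname{Hom}(F,G)\to\operatorname{Ext}^1(F,G(1)).$$
A morphism $f$ lifts if and only if $\operatorname{ob}(f)=0$. We have $\operatorname{ob}(gf)=\operatorname{ob}(g)f+g\operatorname{ob}(f)$. Replacing the lifts by $\tilde F+\xi$ and $\tilde G+\eta$ adds $\eta f-f\xi$ to $\operatorname{ob}(f)$.

**Lemma 3.2.** *Assume $(*)$. Every stable bundle $E$ on $\mathbb X$ has a lift $E^\natural$ to which all endomorphisms of $E$ lift.*

*Proof.* If $\kappa<1$, then $\operatorname{Ext}^1(E,E(1))=D\operatorname{Hom}(E(1),E(\vec\omega))=0$, and any lift will do. Otherwise $k$ is perfect, so the division algebra $\operatorname{End}(E)$ is separable over $k$. For any lift $\tilde E$, the map $\operatorname{ob}$ is a $k$-linear derivation of this algebra. It is therefore inner, say $\operatorname{ob}(f)=f\xi-\xi f$. Take $E^\natural=\tilde E+\xi$. ∎

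**Proposition 3.3.** *Assume $(*)$. One can choose a lift $F^\natural$ of every vector bundle $F$ on $\mathbb X$ so that every morphism $F\to G$ lifts to a morphism $F^\natural\to G^\natural$.*

*Proof.* We first define a filtration. For $s\in\mathbb Q$, let $F^{>s}\subseteq F^{\ge s}$ be the terms of the Harder–Narasimhan filtration. For $i\ge1$, let $F^{s,i}$ be the preimage in $F^{\ge s}$ of the $i$-th term of the socle series of $F^{\ge s}/F^{>s}$, taken among the semistable bundles of slope $s$. Order the pairs $(s,i)$ first by decreasing $s$ and then by increasing $i$. The $F^{s,i}$ form an increasing filtration of $F$ by subbundles, with finitely many jumps. The factor at $(s,i)$ is a direct sum of stable bundles of slope $s$. Every morphism of bundles preserves this filtration.

Moreover, for $\vec\nu=\vec\omega-\vec x_3$, we have
$$\phi(G^{s,i})\subseteq F^{s,i}(\vec\nu)\quad\text{for every }\phi:G\to F(\vec\nu).\tag{3.2}$$
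Indeed, if $\kappa=1$, then $\mathcal O(\vec\nu)$ has slope $0$, and twisting by it preserves the filtration with its indices. If $\kappa<1$, then $\mathcal O(\vec\nu)$ has negative slope, so $\phi$ maps $G^{\ge s}$ into $F^{>s}(\vec\nu)$.

Fix a lift $E^\natural$ as in Lemma 3.2 for each isomorphism class of stable bundles. Lift each factor of $F$ by the corresponding direct sum of bundles $E^\natural$. Since $H^2=0$, extension classes between vector bundles lift from $\mathbb X$ to $\mathcal X_2$. By induction along the filtration, we obtain a filtered lift $F^\natural$ with these factors.

Now let $f:F\to G$ be a morphism. List the indices $(s,i)$ at which $F$ or $G$ jumps, and write $F_h$, $G_h$ for the resulting finite filtrations. Let $\mathcal H^+\subseteq\mathcal H\subseteq\mathcal Hom(F,G)$ be the subbundles of local maps sending every $F_h$ into $G_{h-1}$, respectively into $G_h$. Then
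$$\mathcal H/\mathcal H^+=\bigoplus_h\mathcal Hom(F_h/F_{h-1},\,G_h/G_{h-1}).$$
The filtered maps $F^\natural\to G^\natural$ form a lift of $\mathcal H$, and $f$ is a section of $\mathcal H$. So $\operatorname{ob}(f)$ is the image of a class $o\in H^1(\mathcal H(1))$.

The image of $o$ in $H^1((\mathcal H/\mathcal H^+)(1))$ consists of the obstructions to lifting the maps induced by $f$ on the factors. These maps are matrices whose entries are zero or endomorphisms of stable bundles, so they lift. Hence $o$ comes from $H^1(\mathcal H^+(1))$. It remains to show that the map
$$H^1(\mathcal H^+(1))\to H^1(\mathcal Hom(F,G)(1))$$
is zero. Its Serre dual is the map
$$\operatorname{Hom}(G,F(\vec\nu))\to H^0\big((\mathcal H^+)^\vee(\vec\nu)\big)$$
given by the trace pairing. By (3.2), every $\phi$ in the source preserves the filtrations. Its composite with a local section of $\mathcal H^+$ is thus strictly triangular, and has trace zero. Therefore $\operatorname{ob}(f)=0$. ∎

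### 3.3. The normal form

Let $\mathcal N$ be the following category, which depends only on $k$ and $(a,b,n)$. Its objects are the pairs $(F,\xi)$, where $F$ is a normalized bundle on $\mathbb X$ and $\xi\in\operatorname{Ext}^1(F,F(1))$. The morphisms $(F,\xi)\to(G,\eta)$ are the elements of the kernel of
$$\delta:\operatorname{Hom}(F,G)\to\operatorname{Ext}^1(F,G(1)),\qquad f\mapsto\eta f-f\xi .$$

Assume $(*)$, and fix lifts as in Proposition 3.3. For $M\in\mathcal C$ with normalized lattice $\mathcal F$, write $\mathcal F|_{\mathcal X_2}=F^\natural+\xi$. We call $(F,\xi)$ the *normal form* of $M$, and also of $\rho M$.

Let $N$ be a second object, with normalized lattice $\mathcal G$ and normal form $(G,\eta)$. By Proposition 3.3, the obstruction map for the lifts $\mathcal F|_{\mathcal X_2}$ and $\mathcal G|_{\mathcal X_2}$ is exactly $\delta$. So restriction to $\mathbb X$ makes the normal form an additive functor.

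We also have
$$H^1(\mathcal Hom(\mathcal F,\mathcal G)(2))=0.\tag{3.3}$$
Indeed, $\operatorname{Ext}^1(F,G(j))=0$ for $j\ge2$ by Lemma 2.1. By (3.1), the group in (3.3) is then a quotient of $H^1(\mathcal Hom(\mathcal F,\mathcal G)(j))$ for every $j\ge2$, and the latter vanishes for $j\gg0$.

**Theorem 3.4.** *Assume $(*)$. The normal form is an epivalence $\mathcal C\to\mathcal N$. Consequently, the isomorphism classes of objects in $\operatorname{Fl}(\Lambda)$ are in bijection with those in $\mathcal N$.*

*Proof.* A morphism $f$ with $\delta(f)=0$ lifts to $\mathcal X_2$, and then to $\mathcal X$ by (3.3). So the functor is full. A morphism $\mathcal F\to\mathcal G$ which is invertible on $\mathbb X$ is invertible outside a closed set disjoint from $\mathbb X$, hence everywhere. So the functor reflects isomorphisms.

Let $(F,\xi)\in\mathcal N$. Since $H^2=0$, the bundle $F^\natural+\xi$ lifts successively to all the infinitesimal neighbourhoods $t^j=0$. By Grothendieck's existence theorem for proper Artin stacks [Ol, Theorem 1.4], this compatible system comes from a coherent sheaf $\mathcal F$ on $\mathcal X$. The sheaf $\mathcal F$ is locally free along $\mathbb X$, hence everywhere. Its restriction to $\mathcal X^\circ$ has normal form $(F,\xi)$, so the functor is dense. The last statement follows from Lemma 2.2. ∎

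The objects of rank one have as lattices the normalized line bundles $\mathcal O(\vec l)$. Their normal forms are $(\mathcal O(\vec l),0)$, since $H^1(\mathbb X,\mathcal O(\vec x_3))=0$.

For $M,N$ as above and $r\ge0$, put
$$h_r(M,N)=\ell\,H^1(\mathcal X,\mathcal Hom(\mathcal F,\mathcal G)(-r)).$$

**Lemma 3.5.** *Assume $(*)$. Then*
$$h_r(M,N)=\dim\operatorname{Coker}\delta+\sum_{j=0}^r\dim\operatorname{Ext}^1(F,G(-j)).$$

*Proof.* By (3.3), $h_0(M,N)$ can be computed on $\mathcal X_2$. There the long exact sequence with connecting map $\delta$ gives the formula for $r=0$. For $r\ge1$ we have $\operatorname{Hom}(F,G(-r))=0$, so (3.1) gives $h_r=h_{r-1}+\dim\operatorname{Ext}^1(F,G(-r))$. ∎

## 4. Applications to flags and subgroups

In this section we read off the numerical invariants from the normal form, and pass from pairs of flags to chains of submodules. A quantity is called *universal* if it depends only on the normal forms of the objects involved, and not on the ring $\Lambda$ of length $n$ with residue field $k$. By Lemma 3.5, each $h_r(M,N)$ is universal.

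### 4.1. Lengths and types

**Proposition 4.1.** *Assume $(*)$. For $M,N\in\mathcal C$ and $V=\rho M$, the following are universal:*

1. *the dimension vector of $V$;*
2. *the lengths of the modules $V/(U_i+W_j)$;*
3. *the length of $\operatorname{Hom}_{\operatorname{Fl}(\Lambda)}(\rho M,\rho N)$.*

*Proof.* Let $\mathcal F,\mathcal G$ be the normalized lattices of $M,N$.

(1) The rank of $U_i/U_{i-1}$ is the $\mathfrak o$-rank of $(M/xM)_{i,0}$. On the divisor $x=0$ of $\mathcal X$ the elements $y,z$ are invertible, and the degree zero part of its coordinate ring is $\mathfrak o$. The component of degree $i\vec x_1$ of $\mathcal F/x\mathcal F$ is therefore a free $\mathfrak o$-module. Inverting $\pi$ shows that its rank is the rank in question. Reducing modulo $\pi$ shows that it is determined by $F/xF$. The second flag is treated in the same way.

(2) Let $0\le i<a$ and $0\le j<b$, and put $\vec d=(a-i)\vec x_1$ and $\vec e=(b-j)\vec x_2$. The Koszul complex
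$$0\to\mathcal F(-\vec d-\vec e)\to\mathcal F(-\vec d)\oplus\mathcal F(-\vec e)\xrightarrow{(x^{a-i},\,y^{b-j})}\mathcal F\to0$$
is exact on $\mathcal X$, since $x$ and $y$ have no common zero. Each summand in it has the form $\mathcal Hom(\mathcal L,\mathcal F)(-r)$, with $\mathcal L$ a normalized line bundle and $r\ge0$. By Proposition 3.1, its global sections are the corresponding graded component of $M$. Hence the cokernel of the last map on global sections is
$$M_{0,0}/(x^{a-i}M_{i,0}+y^{b-j}M_{0,j})=V/(U_i+W_j).$$
By the long exact sequence, its length is an alternating sum of numbers $h_r(M_0,M)$ with $M_0$ of rank one. So it is universal.

(3) Let $\mathfrak p,\mathfrak q\subseteq\operatorname{Hom}_\Lambda(\rho M,\rho N)$ consist of the maps preserving the first and the second flag, respectively. Put
$$e(M,N)=\ell\big(\operatorname{Hom}_\Lambda(\rho M,\rho N)/(\mathfrak p+\mathfrak q)\big).$$
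The lengths of $\mathfrak p$, $\mathfrak q$ and $\operatorname{Hom}_\Lambda(\rho M,\rho N)$ are determined by the dimension vectors. Hence $\ell(\mathfrak p\cap\mathfrak q)$ is universal if and only if $e(M,N)$ is.

Suppose first that $N$ has rank one. Then $\mathfrak p\cap\mathfrak q=\operatorname{Hom}_\Lambda(V/(U_i+W_j),\Lambda)$ for suitable $i,j$. Since $\Lambda$ is self-injective, the claim follows from (2).

In general, apply $\operatorname{Hom}_{\mathcal C}(-,N)$ to (2.1). This gives an exact sequence
$$0\to\operatorname{Hom}(M,N)\to\operatorname{Hom}(M^1,N)\oplus\operatorname{Hom}(M^2,N)\to\operatorname{Hom}(M^0,N).$$
The last term consists of all $Q$-linear maps $M_{0,0}\to N_{0,0}$. The image of the last arrow contains all multiples of $u$ and of $v$, and it reduces to $\mathfrak p+\mathfrak q$. So its cokernel has length $e(M,N)$.

By Proposition 3.1, the maps in (2.1) extend to the normalized lattices $\mathcal F^0,\mathcal F^1,\mathcal F^2,\mathcal F$. Dualizing, we get a complex of vector bundles in degrees $0,1,2$,
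$$\mathcal E^\bullet:\qquad\mathcal F^\vee\to(\mathcal F^1)^\vee\oplus(\mathcal F^2)^\vee\to(\mathcal F^0)^\vee ,$$
which is exact on $\mathcal X^\circ$. Its cohomology sheaves are killed by a power of $t$. Filtering them by powers of $t$ and taking the alternating sum defines a class $\gamma_M\in K_0(\mathbb X)$.

We compute the Euler characteristic of the hypercohomology of $\mathcal E^\bullet\otimes\mathcal G(-r)$ in two ways: from its cohomology sheaves, and from the cohomology groups of its terms. Using Proposition 3.1 for the groups $H^0$, we obtain for all $r\ge0$
$$e(M,N)=h_r(M,N)-h_r(M^1,N)-h_r(M^2,N)+h_r(M^0,N)+\chi\big(\gamma_M\otimes G(-r)\big).\tag{4.1}$$

Now let $M',N'$ be objects over a second ring, with the same normal forms as $M,N$. By (1), $M^i$ and $M'^{\,i}$ are direct sums of the same objects of rank one. So the four terms $h_r$ in (4.1) agree for the two rings, and
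$$e(M,N)-e(M',N')=\chi\big((\gamma_M-\gamma_{M'})\otimes G(-r)\big).$$
The left-hand side vanishes when $N$ has rank one. The corresponding bundles $G(-r)$ are all the line bundles of slope $<1$, and these generate $K_0(\mathbb X)$. Hence the right-hand side vanishes for every $G$. ∎

For $V\in\operatorname{Fl}(\Lambda)$ and indices $1\le i<i'\le a$, $1\le j<j'\le b$, put
$$K_{ij}^{i'j'}(V)=(U_{i'}\cap W_{j'})\big/(U_i\cap W_{j'}+U_{i'}\cap W_j).$$
In particular, $K^{ab}_{ij}(V)=V/(U_i+W_j)$.

**Theorem 4.2.** *Assume $(*)$. Let $\Lambda$ and $\Lambda'$ have length $n$ and residue field $k$. Matching normal forms gives a bijection between the isomorphism classes of objects in $\operatorname{Fl}(\Lambda)$ and in $\operatorname{Fl}(\Lambda')$. It preserves direct sums, endomorphism rings modulo their radicals, dimension vectors, lengths of Hom spaces, and the types of all the modules $K^{i'j'}_{ij}(V)$.*

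*Proof.* By Theorem 3.4 and Proposition 4.1, only the types remain to be considered. Fix the four indices. For $0\le l\le n$, let $T_l=\Lambda e_1\oplus\Lambda e_2$ carry the following flags. The first jumps to $\Lambda e_1$ at $i$, and to $T_l$ at $i'$. The second jumps to $\Lambda(e_1+\pi^le_2)$ at $j$, and to $T_l$ at $j'$.

Every object with this dimension vector is isomorphic to some $T_l$, and $l$ is the length of $T_l/(U_i+W_j)$. So the bijection sends $T_l$ to the object $T_l$ over $\Lambda'$.

A morphism $T_l\to V$ is a pair $w_1\in U_i\cap W_{j'}$, $w_2\in U_{i'}\cap W_{j'}$ with $w_1+\pi^lw_2\in W_j$. The projection to $w_2$ has kernel $U_i\cap W_j$. Its image consists of those $w_2$ whose class in $K=K^{i'j'}_{ij}(V)$ is killed by $\pi^l$. Therefore
$$\ell\operatorname{Hom}(T_l,V)-\ell\operatorname{Hom}(T_0,V)=\ell\{w\in K\mid\pi^lw=0\}.$$
These numbers are universal, and they determine the type of $K$. ∎

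This proves Theorem 1.3. If $k$ is finite, the order of $\operatorname{Aut}(V)$ is determined by the length of $\operatorname{End}(V)$ and by $\operatorname{End}(V)/\operatorname{rad}$. So under $(*)$, the number and the sizes of the parabolic double cosets are the same in $GL_N(\mathbb Z/p^n)$ and in $GL_N(\mathbb F_p[T]/(T^n))$.

### 4.2. Chains of submodules

Take $a=2$ and $b=m+1$, and write $U=U_1$. Define a functor $\sigma:\operatorname{Fl}(\Lambda)\to\mathcal S_m(\Lambda)$ by sending $V$ to the chain
$$A_j=(W_{j+1}+U)/(W_1+U),\qquad 1\le j\le m .$$
With $A_0=0$, we have
$$A_j/A_i\cong K^{2,\,j+1}_{1,\,i+1}(V)\qquad(0\le i<j\le m).\tag{4.2}$$
The next lemma plays the role of the main equivalence of [KLM]. The relation between double cosets and embeddings is also used in [OPV].

**Lemma 4.3.** *The functor $\sigma$ is full and dense. The indecomposable objects which it kills are the $m+2$ objects of rank one with $V=U$ or $V=W_1$. The kernel of $\operatorname{Hom}(V,V')\to\operatorname{Hom}(\sigma V,\sigma V')$ has length*
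$$\sum_{j=1}^{b}\operatorname{rank}(W_j/W_{j-1})\cdot\ell(U'\cap W'_j)\ +\ \operatorname{rank}(V/U)\cdot\ell\big((W_1'+U')/U'\big).$$

*Proof.* We factor $\sigma$ into two steps.

The first step sends $V$ to the chain of the submodules $B_j=(W_j+U)/U$ of the free module $B_b=V/U$. Every chain in a free module arises in this way: choose free modules $W_1\subseteq\cdots\subseteq W_b$, each a summand of the next, with compatible surjections $W_j\to B_j$, and let $U$ be the kernel of $W_b\to B_b$. A morphism of chains lifts to $V\to V'$ by choosing images for a basis adapted to the $W_j$. The morphisms killed in this step are the linear maps sending each $W_j$ into $U'\cap W_j'$. They account for the first term of the formula.

The second step divides by $B_1$. It is dense because $A_m$ has a free cover, and full because $B_b$ is free. It kills exactly the linear maps $B_b\to B_1'$, which account for the second term.

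Finally, $\sigma V=0$ means $V=U+W_1$. Then $W_1\to V/U$ splits, so $V=U\oplus C$ with $C\subseteq W_1$. This is a decomposition in $\operatorname{Fl}(\Lambda)$, and both summands are direct sums of objects of rank one. ∎

Both categories are Krull–Schmidt. So $\sigma$ induces a bijection from the indecomposables which it does not kill to the indecomposables of $\mathcal S_m(\Lambda)$. This bijection preserves endomorphism rings modulo their radicals.

**Theorem 4.4.** *Assume that $(m-1)(n-4)\le8$, and that $k$ is perfect if equality holds. Let $\Lambda$ and $\Lambda'$ have length $n$ and residue field $k$. Then there is a bijection between the isomorphism classes of objects in $\mathcal S_m(\Lambda)$ and in $\mathcal S_m(\Lambda')$ which preserves direct sums, the types of all $A_j/A_i$ with $0\le i<j\le m$, and the lengths of Hom spaces. For finite $k$ it preserves the orders of automorphism groups.*

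*Proof.* For $a=2$ and $b=m+1$, the hypothesis is exactly $(*)$. The bijection of Theorem 4.2 matches the indecomposables killed by $\sigma$, so it induces a bijection for $\mathcal S_m$. The types are preserved by (4.2).

All terms of the formula in Lemma 4.3 are determined by the dimension vectors and the lengths of the $V'/(U'+W_j')$. So the lengths of Hom spaces are preserved as well. The endomorphism rings modulo their radicals are also preserved, which gives the last statement. ∎

### 4.3. The finite and tame cases

**Theorem 4.5.** *Assume that $\frac1a+\frac1b+\frac1n\ge1$, and let $k$ be arbitrary. Then the indecomposable objects of $\operatorname{Fl}_{a,b}(\Lambda)$ are in bijection with the indecomposable vector bundles on $\mathbb X(a,b,n)$ of slope in $[0,1)$.*

*If $a=2$ and $b=m+1$, the indecomposable objects of $\mathcal S_m(\Lambda)$ are in bijection with the same bundles, except for the $m+2$ line bundles $\mathcal O(\vec l)$ among them with*
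$$\vec l\notin\{0,\vec x_2,\dots,(m-1)\vec x_2\}+\mathbb Z\vec x_3 .$$

*Proof.* Here $\kappa\le0$, so $\operatorname{Ext}^1(F,F(1))=0$ for normalized $F$ by Lemma 2.1. Thus $\mathcal N$ is the category of normalized bundles. By Serre duality, $\kappa\le0$ also forces every Harder–Narasimhan filtration to split. So the indecomposable bundles are semistable, and Theorem 3.4 gives the first statement.

Let $\vec l\equiv i_0\vec x_1+j_0\vec x_2$ modulo $\mathbb Z\vec x_3$. The flags attached to $\mathcal O(\vec l)$ jump at the indices $i\equiv-i_0\pmod a$ and $j\equiv-j_0\pmod b$. By Lemma 4.3, the object is killed by $\sigma$ exactly when $i=1$ or $j=1$. This gives the second statement. ∎

Theorem 1.1 is the case $m=2$.

**Remark 4.6.** (1) For $n=5$, the Auslander–Reiten quiver of the vector bundles on $\mathbb X(2,3,5)$ is $\mathbb Z\tilde{\mathbb E}_8$, and $\kappa=-1/6$. So $9\cdot6=54$ indecomposable bundles have slope in $[0,1)$. We recover the $54-4=50$ indecomposables of [RW].

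(2) For $n=6$, the tubular mutations of [LM], which are defined over any field, identify the semistable bundles of each slope with the torsion sheaves on $\mathbb X(2,3,6)$. Hence the indecomposable embeddings into abelian groups annihilated by $p^6$ are parametrized, with four values omitted, by the following data:

- a rational number in $[0,1)$;
- a closed point of $\mathbb P^1_{\mathbb F_p}$;
- a simple sheaf at this point, for which there are $2$, $3$ and $6$ choices at the three weighted points and one choice elsewhere;
- a positive integer, the length of the torsion sheaf.

By Theorem 4.4, all results of [RS2] on the types of $A$, $B$ and $B/A$ for indecomposable pairs over $\mathbb F_p$, and on the number of such pairs, hold for abelian groups.

### 4.4. A bound on the weights is necessary

We finish by showing that Theorem 4.2 fails if $(*)$ is simply dropped. The argument uses von Staudt's construction of addition in a projective plane.

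**Proposition 4.7.** *Let $p$ be a prime and $a=b=p^2+p+2$. There is no bijection between the isomorphism classes of objects in $\operatorname{Fl}_{a,b}(\mathbb F_p[T]/(T^4))$ and in $\operatorname{Fl}_{a,b}(\mathbb Z/p^4)$ which preserves dimension vectors, the types of the modules $V/(U_i+W_j)$, and the lengths of Hom spaces.*

*Proof.* Put $r=a-1$. Let $\Lambda$ be either ring, and put $\bar\Lambda=\Lambda/(\pi^2)$. For a free module $C$ of rank $d$ and linear forms $\lambda_1,\dots,\lambda_r:C/\pi^2C\to\bar\Lambda$, define $V(\lambda)=C\oplus\Lambda e_1\oplus\cdots\oplus\Lambda e_r$ with the flags
$$U_{i+1}=C+\langle e_1,\dots,e_i\rangle,\qquad W_1=\Big\{c+\pi^2\sum_i\lambda_i(c)e_i\ \Big|\ c\in C\Big\},\qquad W_{j+1}=W_1+\langle e_{r-j+1},\dots,e_r\rangle .$$

An object with this dimension vector is isomorphic to some $V(\lambda)$ if and only if
$$W_1\subseteq U_1+\pi^2V\qquad\text{and}\qquad U_{i+1}+W_{r-i+1}=V\quad(0\le i\le r).$$
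For the nontrivial implication, take $C=U_1$, and choose $e_i\in U_{i+1}\cap W_{r-i+2}$ nonzero modulo $U_1+\pi V$. These conditions can be read from the types of the $V/(U_i+W_j)$. So a bijection as in the statement preserves the class of objects $V(\lambda)$.

For $J\subseteq\{1,\dots,r\}$, let $T_J=V(\mu)$ with $C=\Lambda$, where $\mu_i=0$ for $i\in J$ and $\mu_i=1$ otherwise. In any $V(\lambda)$ we have $V/(U_i+W_{r-i+1})\cong\Lambda/\pi^2\lambda_i(C)$. Hence $T_J$ is determined by its dimension vector and these types, and the bijection sends $T_J$ to $T_J$.

A morphism $T_J\to V(\lambda)$ has the form
$$1\mapsto c,\qquad e_i\mapsto c_i+\alpha_ie_i+\pi^2\sum_{j<i}\lambda_j(c_i)e_j ,$$
with $c,c_i\in C$ and $\alpha_i\in\Lambda$. The only constraint is that $\lambda_i(c)=\alpha_i\mu_i$ in $\bar\Lambda$ for all $i$. So $\ell\operatorname{Hom}(T_J,V(\lambda))$ equals $\ell(\bigcap_{i\in J}\ker\lambda_i)$ plus a constant depending only on $d$, $r$ and $|J|$. Therefore the bijection preserves the length of the span of $\{\lambda_i\}_{i\in J}$, for every $J$.

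Now take $d=3$ and $\Lambda=\mathbb F_p[T]/(T^4)$, and let the $\lambda_i\in\mathbb F_p^3$ represent the $r$ points of $\mathbb P^2(\mathbb F_p)$. The image of $V(\lambda)$ yields vectors $\lambda_i'\in(\mathbb Z/p^2)^3$ such that each subfamily spans a module of length twice the rank of the corresponding $\lambda_i$. We thus obtain a map $\theta:\mathbb P^2(\mathbb F_p)\to\mathbb P^2(\mathbb Z/p^2)$ which preserves collinearity and sends non-collinear triples to bases. In particular, $\theta$ commutes with joining two distinct points and with intersecting two distinct lines.

Say that an integer vector $w$ is *fixed* if $\theta(w\bmod p)=w\bmod p^2$. After a change of coordinates, $[1,0,0]$, $[0,1,0]$, $[0,0,1]$ and $[1,1,1]$ are fixed. Then so are $[1,0,1]$ and $[0,1,1]$. Suppose that $[1,j,0]$ is fixed. The line through $[1,j,0]$ and $[0,0,1]$ meets the line through $[1,0,1]$ and $[0,1,0]$ in $[1,j,1]$. The line through $[1,j,1]$ and $[0,1,1]$ meets the line through $[1,0,0]$ and $[0,1,0]$ in $[1,j-1,0]$. So $[1,j-1,0]$ is fixed.

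By induction $[1,-p,0]$ is fixed. Hence $[1,-p,0]=[1,0,0]$ in $\mathbb P^2(\mathbb Z/p^2)$, a contradiction. ∎
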